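\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[width=460pt,height=650pt]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\MI}{\mathcal I}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dH}{\dim_{\mathrm H}}
\newcommand{\dB}{\dim_{\mathrm B}}
\newcommand{\dD}{\dim_{\mathrm D}}
\newcommand{\dL}{\dim_{\mathrm L}}
\newcommand{\dUB}{\overline{\dim}_{\mathrm B}}
\newcommand{\dLB}{\underline{\dim}_{\mathrm B}}
\newcommand{\HBA}{\mathbb H_{BA}}

\title{Carpets and planar self-affine sets without separation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
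We determine the Hausdorff and box-counting dimensions of all diagonally aligned self-affine carpets in the plane, with no separation assumption. They are limits of the Bara\'nski and Feng--Wang formulas over the iterates of the IFS, where translations need to be rounded only in a coordinate whose projection has dimension one. We further prove that the Hausdorff dimension of every planar self-affine set equals its dynamical dimension, and that the box-counting dimension exists unless the linear parts have exactly one common invariant line. In that last case we give an example for which it does not exist.
\end{abstract}

\section{Introduction}

Throughout, an iterated function system (IFS) is a finite set $\G$ of invertible affine contractions of $\R^2$. Its attractor is the non-empty compact set $\Lambda$ satisfying $\Lambda=\bigcup_{S\in\G}S(\Lambda)$. We write $\dH$ for the Hausdorff dimension and $N_\delta(E)$ for the least number of balls of radius $\delta$ covering $E$. The lower and upper limits of $\log N_\delta(E)/\log(1/\delta)$ are denoted by $\dLB E$ and $\dUB E$. When they agree, the box-counting dimension $\dB E$ is said to exist.

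Separated carpets were treated by Bedford \cite{Be}, McMullen \cite{Mc}, Lalley and Gatzouras \cite{LG}, Bara\'nski \cite{Bar}, and Feng and Wang \cite{FW}. B\'ar\'any and David \cite{BD} allowed exact overlaps. They assumed the asymptotic weak separation condition (AWSC) for both coordinate projections, or for one projection together with an ordering and a planar separation condition. They then obtained the Hausdorff dimension (for orientation preserving maps) and the box-counting dimension from the formulas of the separated case, applied to high iterates of $\G$.

In another direction, the exact overlaps conjecture on the line was recently proved by OpenAI \cite{OA} and by Kittle and Kogler \cite{KK}, following the work of Hochman \cite{Ho}. Rapaport \cite{Ra} extended it to diagonal systems in which no coordinate projection has exact overlaps. These results leave open the carpets whose projections have exact overlaps but are not weakly separated.

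For general self-affine sets, two expected properties fail in $\R^3$. Das and Simmons \cite{DS} showed that the Hausdorff dimension can exceed the dynamical dimension, that is, the supremum of the dimensions of invariant measures. Banaji \cite{Ban} showed that the box-counting dimension need not exist. Both questions are listed as open in the plane in \cite[Section 1.4]{Ban}. Positive answers under separation and irreducibility assumptions are given in \cite{BHR,HR}.

We remove all separation and orientation assumptions from the theorems of B\'ar\'any and David, and we answer both planar questions.

\subsection{Setup}

Let $\G_n$ be the set of distinct $n$-fold compositions of maps of $\G$, and let $\G^*=\bigcup_{n\ge1}\G_n$. We call $\G$ a \textbf{carpet} if its maps have the form
\[
S(x,y)=(r_{S,1}x+t_{S,1},\ r_{S,2}y+t_{S,2}),\qquad 0<|r_{S,\ell}|<1 .
\]
Let $\pi_1,\pi_2$ be the coordinate projections, let $\pi_\ell S$ be the similarity $x\mapsto r_{S,\ell}x+t_{S,\ell}$, and put $s_\ell=\dB\pi_\ell\Lambda$. We use only one consequence of the AWSC for $\pi_\ell\G$: each point lies in at most $2^{o(n)}$ of the sets $T(\pi_\ell\Lambda)$, $T\in\pi_\ell\G_n$, uniformly in the point.

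Call the coordinate $\ell$ \textbf{exceptional} if $s_\ell=1$ and $\pi_\ell\G$ fails the AWSC. Let $\widetilde S$ be obtained from $S$ by replacing $t_{S,\ell}$ with $r_{S,\ell}\lfloor t_{S,\ell}/r_{S,\ell}\rfloor$ in each exceptional coordinate. For a family $W$ of maps, $\widetilde W$ is the set $\{\widetilde S:S\in W\}$.

Let $S$ be a random diagonal map, put $\chi_\ell=-\E\log|r_{S,\ell}|$, and choose $\ell$ with $\chi_\ell\le\chi_{3-\ell}$. With $H$ denoting Shannon entropy, set
\[
D(S)=\frac{H(S)}{\chi_{3-\ell}}+\Big(\frac1{\chi_\ell}-\frac1{\chi_{3-\ell}}\Big)H(\pi_\ell S).
\]
The Bara\'nski formula $\HBA(W)$ is the maximum of $D(S)$ over all distributions on $W$.

For an arbitrary IFS, let $\dD\G$ be the supremum of the dimensions of the self-affine measures generated by finite subsets of $\G^*$. The usual tower construction turns such a measure into an ergodic shift-invariant measure on $\G^{\mathbb N}$ whose projection has the same dimension. So the dynamical dimension lies between $\dD\G$ and $\dH\Lambda$.

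\subsection{Main results}

\subsubsection{Hausdorff dimension}

\begin{theorem}[Hausdorff dimension]\label{th}
Every planar IFS satisfies $\dH\Lambda=\dD\G$. If $\G$ is a carpet, then
\[
\dH\Lambda=\lim_{n\to\infty}\HBA(\widetilde\G_n).
\]
\end{theorem}

\subsubsection{Box-counting dimension}

\begin{theorem}[Box-counting dimension]\label{tb}
The box-counting dimension of $\Lambda$ exists unless the linear parts of $\G$ have exactly one common invariant line. If $\G$ is a carpet, then
\[
\dB\Lambda=\lim_{n\to\infty}\max\{d_n^1,d_n^2\},\qquad\text{where}\quad
\sum_{S\in\widetilde\G_n}|r_{S,\ell}|^{s_\ell}|r_{S,3-\ell}|^{d_n^\ell-s_\ell}=1 .
\]
\end{theorem}

Thus the formulas of \cite{BD} hold unchanged as soon as each projection either satisfies the AWSC or has dimension less than one. Under the alternative hypothesis of \cite{BD}, rounding merges at most $2^{o(n)}$ maps at a time, so that case is recovered too. Rounding cannot be omitted in general: for a free system with sufficiently many maps of a given linear part, the unrounded formulas exceed $2$.

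Both proofs use the theorem of \cite{OA,KK}, which at present is available in preprint form. It is stated below as Theorem~\ref{thm:rate}.

\subsection{Example}

The exception in Theorem~\ref{tb} is necessary.

\begin{theorem}\label{tex}
Let $0<\theta<1/3$, and let $\eta=2^{-k}$, $k\in\mathbb N$, be so small that $2^{-\theta}+2\eta^\theta<1$. For $\tau\in(0,1)$, let $\Lambda_\tau$ be the attractor of the six maps
\begin{align*}
F_u(x,y)&=\Big(\frac x4,\ \frac y2+u\Big), && u\in\{0,1,\tau,1+\tau\},\\
G_i(x,y)&=\Big(\frac{x+i}2,\ \frac{x+i}2+\eta(y-x)\Big), && i\in\{0,1\}.
\end{align*}
For a residual set of $\tau$,
\[
\dLB\Lambda_\tau\le1+\theta<\tfrac43\le\dUB\Lambda_\tau .
\]
\end{theorem}

One may take $\theta=1/4$ and $\eta=2^{-16}$. This answers Question 1.4 of \cite{Ban} negatively. By the lifting argument given there, it also answers Question 1.5, on strongly separated sets in $\R^3$. The digit set, the Liouville-type parameter and the interpolation between two counts of translations are adapted from Banaji's example. The new ingredient is a shear, which takes the place of his third coordinate. The proof, in the last section, is independent of the rest of the paper.

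\section{Preliminaries}

\subsection{Notations}

Logarithms are in base $2$, and $\MI(X;Y)$ denotes mutual information. For a real random variable $X$ and a random point $z=(x,y)$, put
\[
[X]_t=\lfloor2^{\lfloor t\rfloor}X\rfloor,\qquad [z]_{p,q}=([x]_p,[y]_q),\qquad [z]_t=[z]_{t,t}.
\]
We write $H_t^{t'}(X\mid P)=H([X]_{t'}\mid[X]_t,P)$, and omit $P$ when it is trivial. We often use that $H(Y\mid X)\le\log K$ if $X$ determines $Y$ up to $K$ choices.

Let $S$ be a random element of a finite subset of $\G^*$, and let $S_1,S_2,\dots$ be independent copies of it. The law $\mu_S$ of $z_S=(x_S,y_S)=\lim_kS_1\cdots S_k(0)$ is the associated self-affine measure. We write $\mu_W$ if $S$ is uniform on $W$. These measures are exact dimensional \cite{Fe}, so $H([z_S]_t)/t\to\dim\mu_S$. If $0<\chi\le\chi'$ are the Lyapunov exponents and $h=H(S)$, the Lyapunov dimension is
\[
\dL\mu_S=\min\{2,\ h/\chi,\ 1+(h-\chi)/\chi'\}.
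\]

Fix a closed disc $B$ centred at $0$ that every map of $\G$ sends into itself. A linear change of coordinates makes $B$ an ellipse, which is harmless. In suitable coordinates, every IFS is of one of the following types.
\begin{itemize}
\item \textbf{Conformal}: all maps are similarities.
\item \textbf{Strongly irreducible} and not conformal: the linear parts preserve no non-empty finite set of lines.
\item \textbf{Box-like}: each linear part is diagonal or antidiagonal.
\item \textbf{Triangular}: the vertical line is the only common invariant line.
\end{itemize}
Indeed, an invariant finite set of at least three lines makes the projective action finite, so that $\G$ is conformal. An invariant pair of lines makes $\G$ box-like.

In the box-like case, let $2^{-p(g)}$ and $2^{-q(g)}$ be the moduli of the non-zero entries in the first and second rows of the linear part of $g$. The maps of $\G_n$ have only $n^{O(1)}$ linear parts. Let $\D$ be the set of diagonal maps in $\G^*$, and $\D_n=\D\cap\G_n$. If antidiagonal maps occur, we pass to an odd iterate so that all entries have modulus less than one, and fix an antidiagonal $\sigma\in\G$. In that situation each $\pi_\ell\Lambda$ contains a similar copy of the other, and we call $\ell$ exceptional if $\dH\pi_\ell\Lambda=1$.

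\subsection{Separated subsystems}\label{sec:sep}

Suppose that the sets $g(B)$, $g\in W$, are disjoint, and that all singular values of these maps are at least $2^{-t}$. Then a ball of radius $2^{-kt}$ meets boundedly many level-$k$ cylinders, and so
\begin{equation}\label{eq:triv}
\dim\mu_W\ge(\log\#W)/t .
\end{equation}
Choosing small cylinders around the points of a maximal separated set gives the well-known equalities $\dUB\Lambda=\dH\Lambda=\dD\G$ in the conformal case; compare \cite{Fa}.

The same argument applies to the projections of a box-like set, after keeping the most frequent linear part and appending $\sigma$ if necessary. It shows that $s_\ell=\dB\pi_\ell\Lambda$ exists, that it equals $\dH\pi_\ell\Lambda$, and that
\begin{equation}\label{eq:proj}
s_1=\sup_W(\log\#W)/p .
\end{equation}
Here $W\subset\D$ ranges over the families with a common value $p$ of $p(g)$ and with disjoint intervals $\pi_1g(B)$.

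Affine maps act on pairs consisting of a point and a direction. Let $\F_\Theta$ be the set of pairs whose point lies in $B$ and whose slope lies in $[-\Theta,\Theta]$. We call $W$ \textbf{flag separated} if, for some $\Theta>0$, the sets $g\F_\Theta$, $g\in W$, are disjoint subsets of $\F_\Theta$. If $g,g'$ are then distinct words over $W$ of equal length, $g^{-1}g'$ moves $\F_\Theta$ off itself. So $g^{-1}g'$ lies outside a fixed neighbourhood of the identity. In particular, $W$ is exponentially separated in the sense of \cite{HR}.

\subsection{Dimension estimates}

\begin{theorem}[Feng and Hu {\cite[Theorems 2.8 and 2.11]{FH}}]\label{thm:FH}
Let $S$ be a random diagonal map. Then $\dim\pi_\ell\mu_S=\MI(\pi_\ell S_1;\pi_\ell z_S)/\chi_\ell$ for $\ell=1,2$. If $\chi_\ell\le\chi_{3-\ell}$, then
\[
\dim\mu_S=\frac{\MI(S_1;z_S)}{\chi_{3-\ell}}+\Big(\frac1{\chi_\ell}-\frac1{\chi_{3-\ell}}\Big)\MI(\pi_\ell S_1;\pi_\ell z_S).
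\]
\end{theorem}

The mutual informations here are the projection entropies of \cite{FH} for a Bernoulli measure.

\begin{theorem}[OpenAI \cite{OA}; Kittle and Kogler \cite{KK}]\label{thm:rate}
Let $T_1,T_2,\dots$ be i.i.d.\ contracting similarities of $\R$ with finitely many values and Lyapunov exponent $\chi>0$. Their self-similar measure has dimension $\min\{1,h/\chi\}$, where $h=\lim_kH(T_1\cdots T_k)/k$.
\end{theorem}

\begin{theorem}[B\'ar\'any, Hochman and Rapaport]\label{thm:HR}
Suppose that the maps of $W$ have no common fixed point. Then $\dim\mu_W=\dL\mu_W$ in each of the following cases.
\begin{enumerate}
\item[(i)] \cite[Theorem 1.1]{HR} $W$ is strongly irreducible, not conformal, and exponentially separated.
\item[(ii)] \cite[Proposition 6.6]{BHR} The linear parts are $\left(\begin{smallmatrix}a&0\\b_g&c\end{smallmatrix}\right)$ with $|a|<|c|$, they are not simultaneously diagonalisable, and the sets $g(B)$ are disjoint.
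\item[(iii)] \cite[Theorem 1.7]{HR} The linear parts are $\left(\begin{smallmatrix}a&0\\b_g&c\end{smallmatrix}\right)$ with $|a|>|c|$, they are not simultaneously diagonalisable, $W$ is exponentially separated, $\mu_W$ is not supported on a conic, and $\dim\pi_1\mu_W=1$.
\end{enumerate}
\end{theorem}

A conic is the zero set of a non-zero polynomial of degree at most two. The signs of $a$ and $c$ are immaterial, since one can pass to the second iterate.

\begin{theorem}[Hochman {\cite[Theorem 2.7]{Ho}}]\label{thm:inv}
For $\eps>0$ and $m\in\mathbb N$ there is $\delta>0$ such that the following holds for all large $l$. Let $U,V$ be independent with values in $[0,1)$, and suppose that $H([U+V]_l)<H([V]_l)+\delta l$. Then for all but at most $\eps l$ indices $1\le i\le l$, one of these events has probability greater than $1-\eps$:
\begin{itemize}
\item the conditional law of $[V]_{i+m}$ given $[V]_i$ has entropy greater than $(1-\eps)m$;
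\item the conditional law of $[U]_{i+m}$ given $[U]_i$ has entropy less than $\eps m$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:rates}
Let $S$ have a deterministic diagonal linear part, with exponents $p,q$. For all large $k$,
\[
H([z_S]_{kp,kq})\ge k\big(\MI(S_1;z_S)-O(1)\big),
\]
with an absolute implied constant. The analogous bound holds for each coordinate separately.
\end{lemma}

\begin{proof}
Let $f(k)$ be the left-hand side. Since $H([z_S]_{kp,kq}\mid S_1)=f(k-1)+O(1)$, we have $f(k)-f(k-1)=\MI(S_1;[z_S]_{kp,kq})+O(1)$. The last mutual information increases to $\MI(S_1;z_S)$. The proof for one coordinate is the same.
\end{proof}

\section{Counting overlaps}

This section provides a substitute for weak separation. For exponentially separated systems without exact overlaps, results related to Proposition~\ref{prop:array} were obtained by Barral and Feng \cite{BF} and by Jordan and Rapaport \cite{JR}. We need to allow exact overlaps, and digit sets that vary with the position.

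\subsection{Sums of digit sets}

Given $\eps$ and $m$, let $F_t^{t'}(V)$ be the sum, over $\lfloor t\rfloor\le i<\lfloor t'\rfloor$, of the probabilities of the first event in Theorem~\ref{thm:inv}. We first remove independence from that theorem.

\begin{lemma}\label{lem:growth}
For $\eps>0$ and $m\in\mathbb N$ there are $\delta,C_1>0$ with the following property. If $U,V,P$ take finitely many values, $U,V$ are real, and $t_0<t_1$, then
\[
H_{t_0}^{t_1}(U\mid P)\le F_{t_0}^{t_1}(V)+7\eps(t_1-t_0)+\Delta/\delta+C_1\big(\MI(V;U,P)+1\big),
\]
where $\Delta=H([U+V]_{t_1}\mid[U]_{t_0},[V]_{t_0},P)-H_{t_0}^{t_1}(V)$.
\end{lemma}

\begin{proof}
Take $\delta$ from Theorem~\ref{thm:inv} and fix a large $l$. For independent $U,V$ in $[0,1)$,
\begin{equation}\label{eq:lin}
H([U]_l)\le F_0^l(V)+5\eps l+\delta^{-1}\big(H([U]_l+[V]_l)-H([V]_l)\big).
\end{equation}
Indeed, if the hypothesis of Theorem~\ref{thm:inv} fails, the right-hand side is at least $l$. If it holds, then $H([U]_l)=\frac1m\sum_{i=1}^lH_i^{i+m}(U)+O(m)\le F_0^l(V)+4\eps l+O(m)$, while the bracket is at least $-O(1)$.

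In general we may assume that $t_0$ is an integer and that $l$ divides $t_1-t_0$, at the cost of increasing $C_1$. For $t=t_0,t_0+l,\dots,t_1-l$, let $\rho_t$ be the law of $([U]_{t+l},[V]_{t+l})$ given $([U]_t,[V]_t,P)$. Let $\rho'_t$ be the product of the law of $[U]_{t+l}$ given $([U]_t,P)$ and the law of $[V]_{t+l}$ given $[V]_t$. The relative entropy $d_t$ of $\rho_t$ with respect to $\rho'_t$ satisfies
\[
\E d_t=\MI([V]_{t+l};[U]_{t+l},P)-\MI([V]_t;[U]_t,P),
\]
so $\sum_t\E d_t\le\MI(V;U,P)$.

Both laws live on a set of $4^l$ points. By Pinsker's inequality and uniform continuity, the entropy of the sum of the coordinates under $\rho'_t$ exceeds that under $\rho_t$ by at most $\eps\delta l+C_2d_t$, where $C_2=C_2(\eps,\delta,l)$. The expectation of the latter entropy is at most
\[
H_t^{t+l}(U+V\mid[U]_{t_0},[V]_{t_0},P)+O(1).
\]
Now apply \eqref{eq:lin} to the rescaled laws of $U$ given $([U]_t,P)$ and of $V$ given $[V]_t$. Taking expectations and summing over $t$ gives the claim.
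\end{proof}

Fix $C\ge1$. An \textbf{array} of length $N$ consists of reals $\tau_0,\dots,\tau_N$ and non-empty sets $A_0,\dots,A_{N-1}$ such that
\[
C^{-1}\le\tau_{j+1}-\tau_j\le C,\qquad \#A_j\le C,\qquad A_j\subset[-C2^{-\tau_j},C2^{-\tau_j}].
\]
For an integer interval $I=[i,j)$, write $A_I=A_i+\dots+A_{j-1}$, $I^-=\tau_i$ and $I^+=\tau_j$. For $n$ a power of two, an \textbf{$n$-block} is an interval $[kn,(k+1)n)\subset[0,N)$.

\begin{proposition}\label{prop:array}
Fix $C$ and $s<1$. Consider a sequence of arrays with $N\to\infty$ such that
\begin{enumerate}
\item[(a)] every $A_I$ is covered by $C2^{s(I^+-I^-)}$ intervals of length $2^{-I^+}$;
\item[(b)] the proportion of $n$-blocks $I$ for which the set $A_I$ is not $2^{-I^+-Cn}$-separated tends to zero, as first $N\to\infty$ and then $n\to\infty$.
\end{enumerate}
Then every interval of length $2^{-\tau_N}$ contains at most $2^{o(N)}$ points of $A_{[0,N)}$.
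\end{proposition}

\begin{proof}
Suppose that, along a subsequence, some such interval contains at least $2^{cN}$ points, where $c>0$. Let $Y$ be uniform on these points. Fix a representation $Y=\sum_j\xi_j$ with $\xi_j\in A_j$, and put $Y_I=\sum_{j\in I}\xi_j$. For a bounded function $\phi$ of $n$-blocks, let
\[
\langle\phi\rangle_n=\lim_N\frac1N\sum_{I\text{ an $n$-block}}\phi(I),
\]
the limit being taken along a fixed non-principal ultrafilter. Put $h_n=\langle H(Y_I)\rangle_n$ and $a_n=\langle H([Y_I]_{I^+})\rangle_n$. By subadditivity, $h_n$ decreases to a limit $h$. We take all block lengths from a subsequence along which $a_n$ converges to some $a$.

The sums over the blocks preceding $I$ determine $[Y_I]_{I^+}$ up to $O(1)$ choices, because $Y$ lies in a given interval. The chain rule gives
\[
cN\le H(Y)\le\sum_IH(Y_I\mid[Y_I]_{I^+})+O(N/n+n).
\]
Hence $h-a\ge c$.

\emph{Step 1: block sums are rarely uniform.} Fix $0<\eps<(1-s)/4$ and a block length $r$. Let $I$ be an $n$-block with $n>r$, and let $V=Y_I$. For an $r$-block $K\subset I$, let $P_K$ list the sums over the earlier $r$-blocks of $I$. Under the conditional law given $[V]_{K^-}$, let $u_K$ be the entropy of $[V]_{K^+}$, and let $v_K$ be the entropy of $[Y_K]_{K^+}$ given $P_K$.

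Pointwise, $v_K\le u_K+O(1)$. By (a), also $v_K\le s(K^+-K^-)+O(1)$. So
\[
e_K:=\max\{0,u_K-s(K^+-K^-)\}\le u_K-v_K+O(1).
\]
Since $P_K$ determines $[V]_{K^-}$ up to $O(1)$ choices, $\E v_K\ge H([Y_K]_{K^+})-\MI(Y_K;P_K)-O(1)$. Moreover, $\sum_K\E u_K\le H([V]_{I^+})$ and $\sum_K\MI(Y_K;P_K)\le\sum_KH(Y_K)-H(V)$. Therefore
\[
\Big\langle\sum_{K\subset I}\E e_K\Big\rangle_n\le a_n-a_r+h_r-h_n+O(1/r).
\]

If $[i,i+m]\subset[I^-,I^+]$, the law of $[V]_{i+m}$ given $[V]_i$ has entropy at most
\[
sm+O(r)+\sum_{K:\ [K^-,K^+]\subset[i,i+m]}\E(e_K\mid[V]_i).
\]
Fix $m$ large in terms of $r$. This entropy can then exceed $(1-\eps)m$ only if the last sum exceeds $(1-s)m/2$. By Markov's inequality, $F_{I^-}^{I^+}(V)\le\frac2{1-s}\sum_K\E e_K+O(m)$. Consequently,
\begin{equation}\label{eq:porous}
\limsup_n\big\langle F_{I^-}^{I^+}(Y_I)\big\rangle_n\le\gamma_r,\qquad\text{where }\gamma_r\to0\text{ as }r\to\infty .
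\end{equation}

\emph{Step 2: an earlier block adds entropy.} Number the $n$-blocks $I_0,I_1,\dots$, and fix an integer $R\ge C(C+1)$. Except for the blocks excluded in (b), $Y_{I_k}$ is determined by $[Y_{I_k}]_{I_{k+R}^+}$. Since $h-a\ge c$, for every large $n$ there is $1\le i\le R$ with
\begin{equation}\label{eq:noise}
\Big\langle H_{I_{k+i}^-}^{I_{k+i}^+}(Y_{I_k})\Big\rangle_n\ge\frac c{2R},
\end{equation}
the last $R$ blocks being omitted.

Let $n'>n$, and let $J$ be an $n'$-block containing $I_k$ and $I=I_{k+i}$. Apply Lemma~\ref{lem:growth} on $[I^-,I^+]$, with $U=Y_{I_k}$ and $V=Y_I$, and with $P$ listing the sums over the other $n$-blocks of $J$ that precede $I$. Since $Y_J-U-V$ equals the sum of the entries of $P$ up to $O(2^{-I^+})$,
\[
\Delta\le H_{I^-}^{I^+}(Y_J)-H([Y_I]_{I^+})+O(1).
\]
Let $\iota_k$ be the mutual information between $Y_{I_k}$ and the earlier block sums in $J$. Then
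\[
\sum_{I_k\subset J}\iota_k\le\sum_{I_k\subset J}H(Y_{I_k})-H(Y_J),\qquad
\MI(V;U,P)=\iota_{k+i},\qquad \MI(U;P)\le\iota_k+\dots+\iota_{k+i-1}.
\]
Conditioning on $P$ lowers the entropy in \eqref{eq:noise} by at most $\MI(U;P)$. Summing over $k$ and $J$ therefore gives
\[
\frac c{2R}\le\big\langle F_{I^-}^{I^+}(Y_I)\big\rangle_n+7C\eps+\frac{a_{n'}-a_n}\delta+(C_1+R)(h_n-h_{n'})+O_{\eps,m}\Big(\frac1n+\frac n{n'}\Big).
\]
Let $n'\to\infty$ and then $n\to\infty$. By \eqref{eq:porous}, $c/(2R)\le\gamma_r+7C\eps$. This is false for small $\eps$ and large $r$.
\end{proof}

\subsection{Projections of dimension less than one}

Condition (b) may fail for a given IFS. We get around this by deforming the coefficients in a way that preserves all exact overlaps.

\begin{theorem}\label{thm:factors}
Let $\G$ be box-like with $s_1<1$. Then, uniformly in $T_*\in\pi_1\D$,
\[
\#\{T\in\pi_1\D_n:\ T_*=TT'\text{ for some }T'\in\pi_1\D\}\le2^{o(n)} .
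\]
\end{theorem}

\begin{proof}
\emph{Step 1: the deformation.} Let $\mathcal R\subset\R$ be the ring generated by the coefficients of the maps of $\G$. Write its fraction field as $\mathbb Q(\zeta_0)(\vartheta)$, where $\zeta_0\in\R^d$ is a transcendence basis. By the implicit function theorem, the simple root $\vartheta$ of its minimal polynomial continues to a real function $\vartheta(\zeta)$ on a small closed cube $\Omega$ centred at $\zeta_0$. (If $d=0$, then $\Omega$ is a point, which we regard as rational.) This gives ring homomorphisms $f\mapsto f(\zeta)$ from $\mathcal R$ to $\R$. They depend continuously on $\zeta\in\Omega$ and take algebraic values at rational $\zeta$. Applying them to the coefficients gives box-like systems with attractors $\Lambda^\zeta$, uniformly contracting if $\Omega$ is small.

Choose $\kappa>1$ with $\kappa s_1<1$. Shrink $\Omega$ so that, for every word, $p(g)$ at $\zeta_0$ is at most $\kappa$ times its value at any $\zeta\in\Omega$. Let $W$ be a family as in \eqref{eq:proj} for the system at $\zeta$. Its first coordinates generate a free semigroup at $\zeta$. They also do so at $\zeta_0$, since every relation at $\zeta_0$ persists at $\zeta$. Theorem~\ref{thm:rate} gives $s_1\ge\min\{1,\log\#W/(\kappa p)\}$. Hence
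\begin{equation}\label{eq:nearby}
\dB\pi_1\Lambda^\zeta\le\kappa s_1<1\qquad(\zeta\in\Omega).
\end{equation}

Next, let $f\ne0$ be a coordinate of $g(0)-g'(0)$, where $g,g'\in\G_n$. We claim that
\begin{equation}\label{eq:liouville}
\max_{\zeta\in\Omega}|f(\zeta)|\ge2^{-O(n)} .
\end{equation}
Let $M_f$ be the matrix of multiplication by $f$ in the basis $1,\vartheta,\vartheta^2,\dots$ over $\mathbb Q(\zeta_0)$. Let $Q\in\mathbb Z[\zeta]$ be a common denominator for the matrices of the generators of $\mathcal R$. Since $f$ is a signed sum of at most $2n$ monomials of degree at most $n$ in these generators, the entries of $Q^nM_f$ are integer polynomials of degree $O(n)$ with coefficients bounded by $2^{O(n)}$. Its determinant is a non-zero integer polynomial of degree $O(n)$. The coefficients of such a polynomial are at most $2^{O(n)}$ times its maximum on $\Omega$, so the determinant has modulus at least $2^{-O(n)}$ at some $\zeta\in\Omega$. At that point, $Q(\zeta)^nf(\zeta)$ is one eigenvalue and the others are bounded by $2^{O(n)}$. This proves \eqref{eq:liouville}.

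The case $d=0$ of this argument shows that, for each fixed rational $\zeta$, either $f(\zeta)=0$ or $|f(\zeta)|\ge2^{-O_\zeta(n)}$.

\emph{Step 2: finitely many rational points miss a fixed amount of entropy.} Suppose that the theorem fails. Then for infinitely many $n$, some $T_*$ has exponentially many factors $T$. Choose a word for each factor, and cut it at fixed places into $N$ pieces of lengths in $[m,2m)$. The linear parts of the pieces can be chosen in $m^{O(N)}$ ways. So if $m$ is a large constant, at least $2^{cN}$ of the words share all these linear parts, where $c>0$.

Let $L_j$ be the product of the first $j$ linear parts. Let $A_j\subset\mathcal R$ consist of the numbers $\pi_1L_jg(0)$, where $g$ has the length and linear part prescribed for the next piece. Choose one of the retained factors $T$ uniformly. Then $Y=T(0)=\sum_j\xi_j$ with $\xi_j\in A_j$, and $H(Y)\ge cN$. Put $\tau_j(\zeta)=p(L_j(\zeta))$. The identity $T_*=TT'$ persists on $\Omega$, so
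\begin{equation}\label{eq:cluster}
Y(\zeta)=T_*(0)(\zeta)+O(2^{-\tau_N(\zeta)})\qquad(\zeta\in\Omega).
\end{equation}

For fixed rational $\zeta$, the arrays $(A_j(\zeta),\tau_j(\zeta))$ and all their subarrays satisfy (b) without exceptional blocks. They also satisfy (a), by \eqref{eq:nearby}. Indeed, for $I=[i,j)$, the set $A_I(\zeta)$ lies within $O(2^{-I^+})$ of $\pi_1L_i(\zeta)\Lambda^\zeta$. This is a copy, scaled by $2^{-I^-}$, of $\pi_1\Lambda^\zeta$ or of $\pi_2\Lambda^\zeta$. The latter occurs only if there are antidiagonal maps, and then both have the same dimension.

Define $Y_I$, $h_n$ and $h$ as in the preceding proof. For a finite set $Z$ of rational points of $\Omega$, let
\[
Y_I(Z)=(Y_I(\zeta))_{\zeta\in Z},\qquad h_n(Z)=\langle H(Y_I(Z))\rangle_n,\qquad h(Z)=\lim_nh_n(Z).
\]
By \eqref{eq:cluster} and Proposition~\ref{prop:array} applied to subarrays, the sums over the earlier $n$-blocks determine $Y_I(Z)$ up to $2^{o(n)}$ choices, uniformly in $I$ and $N$. The chain rule now gives
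\begin{equation}\label{eq:missed}
h-h(Z)\ge c\qquad\text{for every }Z.
\end{equation}

\emph{Step 3: more points recover a fixed proportion of that entropy.} This step resembles an argument with derivatives in Rapaport and Varj\'u \cite{RV}. Fix $Z$ and $n$. By \eqref{eq:liouville}, there is a finite set $Z'\supset Z$ of rational points with the following property: for each $n$-block $I$ and each non-zero $f\in A_I-A_I$, some $\zeta\in Z'$ has $|f(\zeta)|\ge2^{-I^-(\zeta)-C'n}$. The constant $C'$ does not depend on $Z$ or $n$. The set $Z'$ does not depend on $N$, since only words of length at most $2mn$ are involved.

Let $R$ be a large integer, independent of $Z$ and $n$. Inside a longer block $J$, select the $n$-blocks whose indices lie in one residue class modulo $R$. The values on $Z'$ of their total sum determine each selected $Y_I$. Indeed, at a suitable $\zeta\in Z'$, the first non-zero difference between two choices dominates all later ones, which contribute $O(2^{-I^-(\zeta)-Rn/C})$. Here $C$ bounds the reciprocals of the increments of $\tau_j$ uniformly on $\Omega$.

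Let $P$ list $Y_I$ for the unselected blocks and $Y_I(Z)$ for the selected ones. Then $P$ determines $Y_J(Z)$, and $(P,Y_J(Z'))$ determines $Y_J$. Thus
\[
H(Y_J(Z'))-H(Y_J(Z))\ge H(Y_J\mid P)\ge H(Y_J)-\sum_{I\text{ unselected}}H(Y_I)-\sum_{I\text{ selected}}H(Y_I(Z)).
\]
Average over the residue class and over $J$, and let the length of $J$ tend to infinity. We obtain
\[
h(Z')-h(Z)\ge h-h_n+(h_n-h_n(Z))/R .
\]
Letting $n\to\infty$ and using \eqref{eq:missed}, we find $\sup_{Z'}h(Z')\ge h(Z)+c/R$ for every $Z$. This is impossible, since the supremum is at most $h$.
\end{proof}

\begin{lemma}\label{lem:visible}
Let $\G$ be box-like. Uniformly over random maps $S$ with values in $\D_n$,
\[
\MI(\pi_\ell S_1;\pi_\ell z_S)\ge H(\pi_\ell\widetilde S)-o(n)\quad(\ell=1,2),\qquad \MI(S_1;z_S)\ge H(\widetilde S)-o(n).
\]
\end{lemma}

\begin{proof}
It suffices to show that $H(\pi_\ell\widetilde S_1\mid\pi_\ell z_S)=o(n)$ for each $\ell$. If $\ell$ is exceptional, then $\pi_\ell z_S$ determines $\pi_\ell\widetilde S_1$ up to $n^{O(1)}$ choices. Under the AWSC there are $2^{o(n)}$ choices.

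In the remaining case $s_\ell<1$. Put $T_i=\pi_\ell S_i$. Theorem~\ref{thm:factors} gives
\[
H(T_1\cdots T_k)\ge H(T_1)+H(T_2\cdots T_k)-o(n),
\]
uniformly in $k\ge2$. So the entropy rate of the $T_i$ is at least $H(T_1)-o(n)$. Since $\dim\pi_\ell\mu_S<1$, Theorems~\ref{thm:FH} and~\ref{thm:rate} show that this rate equals $\MI(T_1;\pi_\ell z_S)$.
\end{proof}

\section{Hausdorff dimension}

In the box-like and triangular cases, we build a self-affine measure from the distribution of a long prefix under a Frostman measure. The length of the prefix is chosen so that the relevant projection does not gain dimension between the two side lengths of a cylinder. This choice is related to the arguments of McMullen \cite{Mc} and of Kenyon and Peres \cite{KP}.

\subsection{Choosing a scale}\label{sec:scale}

For a random point $z\in B$, put $\psi_\ell(t)=H([\pi_\ell z]_t)/t$.

\begin{lemma}\label{lem:scale}
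Let $C\ge1$ and $\eps>0$. For every large $j_0$ there is $j_1$ such that the following holds for all $n\ge1$ and all $z$. Let $(p_j)$ and $(q_j)$, $0\le j\le j_1$, start at $0$ and have increments in $[n/C,Cn]$. Then some $j\in[j_0,j_1]$ satisfies
\[
p_j\le q_j\ \text{ and }\ \psi_1(q_j)\le\psi_1(p_j)+\eps,\qquad\text{or}\qquad q_j\le p_j\ \text{ and }\ \psi_2(p_j)\le\psi_2(q_j)+\eps .
\]
\end{lemma}

\begin{proof}
For $t\ge j_0n/C$ we have $0\le\psi_\ell(t)\le2$, and changing $t$ by $O(n)$ changes $\psi_\ell(t)$ by $O(1/j_0)$. If $p_j-q_j$ changes sign on $[j_0,j_1]$, it is $O(n)$ at some $j$, and we are done.

Otherwise we may assume that $p_j\le q_j$ throughout. Suppose that the conclusion fails. Given $j$, let $j'$ be the first index with $p_{j'}\ge q_j$. Then $j\le j'\le(C^2+1)j$, and
\[
\psi_1(p_{j'})\ge\psi_1(q_j)-O(1/j_0)\ge\psi_1(p_j)+\eps/2 .
\]
If $j_1$ is large, this step can be repeated more than $4/\eps$ times starting from $j_0$, a contradiction.
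\end{proof}

Fix $0<s<\dH\Lambda$ and $\eps>0$, and take $j_0,j_1$ as in the lemma. Frostman's lemma and a measurable choice of codings give a random infinite word $\omega$ whose point $z=(x,y)\in\Lambda$ falls in each ball of radius $r$ with probability $O(r^s)$. Let $g_k$ be the map given by the first $k$ letters of $\omega$.

We shall let $n\to\infty$, and condition $\omega$ on the most likely value of some data with $n^{O(1)}$ possible values. After any such conditioning,
\begin{equation}\label{eq:frost}
H([z]_t)\ge st-O(\log n)\qquad\text{for all }t\ge0 .
\end{equation}
Constants in $O(\log n)$ may depend on $j_1$. Constants in $O(n)$ will not depend on $j_0$ or $j_1$.

\subsection{Box-like systems}

Condition on the linear parts of $g_{jn}$ for $j\le j_1$, and apply Lemma~\ref{lem:scale} to their exponents. By symmetry we may assume that it gives $g=g_{jn}$ with $p\le q$. Then
\[
sq-O(\log n)\le H([z]_{p,q})+H([x]_q)-H([x]_p)\le H([z]_{p,q})+(q-p)\psi_1(p)+\eps q .
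\]
Let $S$ be whichever of $g$ and $g\sigma$ is diagonal. Each of $[z]_{p,q}$ and $[S(0)]_{p,q}$ determines the other up to $O(1)$ choices, and $z_S$ determines $[S_1(0)]_{p,q}$ up to $O(1)$ choices. Hence $\MI(S_1;z_S)\ge H([z]_{p,q})-O(1)$. Likewise, $\MI(\pi_1S_1;x_S)\ge p\psi_1(p)-O(1)$. The exponents of $S$ are $p+O(1)$ and $q+O(1)$, so Theorem~\ref{thm:FH} gives
\begin{equation}\label{eq:found}
\dim\mu_S\ge s-2\eps
\end{equation}
for large $n$. Thus $\dD\G=\dH\Lambda$.

Now let $\G$ be a carpet. Every distribution on $\widetilde\G_n$ lifts to $\G_n$. So Lemma~\ref{lem:visible} and Theorem~\ref{thm:FH} give $\limsup_n\HBA(\widetilde\G_n)\le\dH\Lambda$.

For the converse, take $S$ as in \eqref{eq:found}. It has values in $\G_m$, where $m=jn$ is as large as we wish. Given $n'=km+r$ with $0\le r<m$, let $S'=S_1\cdots S_kf$, where $f$ is a fixed word of length $r$. Then $\widetilde{S'}$ determines $[z_S]_{kp,kq}$ up to $O(1)$ choices, coordinate by coordinate. Lemma~\ref{lem:rates} and Theorem~\ref{thm:FH} yield
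\[
\liminf_{n'}\HBA(\widetilde\G_{n'})\ge\dim\mu_S-O(1/m).
\]
This proves the formula in Theorem~\ref{th}.

\subsection{Triangular systems}

After a rotation, the maps are $g(x,y)=(ax+t,\ bx+cy+u)$. Put $p(g)=-\log|a|$ and $q(g)=-\log|c|$, and let $\pi_1g$ be the map $x\mapsto ax+t$. On slopes, $g$ acts by $\lambda\mapsto(b+c\lambda)/a$. We begin with a lower bound in which cylinders may cross.

\begin{lemma}\label{lem:columns}
Let $W$ be a flag separated family of such maps, with common $a$ and $c$ and with $p<q$, whose attractor lies on no conic. Suppose that $W$ splits into $N\ge2$ columns of $M<2^q$ maps each, and that maps from different columns have disjoint intervals $\pi_1g(B)$. Then
\[
\dim\mu_W\ge\frac{\log N}p+\frac{\log M}q .
\]
\end{lemma}

\begin{proof}
Let $\nu=\pi_1\mu_W$, $\alpha=\dim\nu$ and $h=\log(NM)$. A short interval meets only one column. By iteration,
\begin{equation}\label{eq:nu}
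\nu(I)=O(|I|^{(\log N)/p})\qquad\text{for every interval }I.
\end{equation}
So $\alpha\ge(\log N)/p$. Since $p<q$, it suffices to prove that
\begin{equation}\label{eq:goal}
\dim\mu_W\ge\alpha+(h-\alpha p)/q .
\end{equation}

If the linear parts are simultaneously diagonalisable, they commute, and hence are equal. The sets $g(B)$ are then disjoint, and \eqref{eq:goal} follows from Theorem~\ref{thm:FH} after a shear. If they are not, and $\alpha=1$, then $p\le h<p+q$, and Theorem~\ref{thm:HR}(iii) gives \eqref{eq:goal}.

Suppose that $\alpha<1$, and fix $k$. Let $f_0,f_1,\dots$ be independent uniform words of length $k$ over $W$, and let $(x,y)=\lim_l f_0\cdots f_l(0)$. Put $E_j=\pi_1f_j$, $E=(E_j)_j$ and $x_j=\lim_lE_j\cdots E_l(0)$. Then
\[
y=\sum_{j\ge0}c^{kj}\big(b(f_j)x_{j+1}+u(f_j)\big).
\]
Given $E$, let $A_j$ be the set of possible values of the $j$th term, and let $\tau_j=kqj$. The map $E_j$ determines the column of the first letter of $f_j$. Together with that letter it determines the column of the second, and so on. Hence $\#A_j\le M^k$, and condition (a) of Proposition~\ref{prop:array} holds with exponent $(\log M)/q<1$.

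Let $f\ne f'$ be words of length $kl$ with $\pi_1f=\pi_1f'$. Then $f^{-1}f'$ has the form
\[
(x,y)\mapsto\big(x,\ y+c^{-kl}(b'x+u')\big),\qquad b'=b(f')-b(f),\quad u'=u(f')-u(f).
\]
By flag separation, $|c|^{-kl}\max\{|b'|,|u'|\}$ is bounded away from zero. By \eqref{eq:nu} and a union bound, there is $C$ such that $|b'x+u'|>2^{-Cl}$ for all these pairs, outside a set of $x$ of $\nu$-measure at most $2^{-l}$. Each $x_j$ has law $\nu$, so the ergodic theorem gives condition (b) for almost every $E$. Since $\nu$ has no atoms, almost surely distinct choices of $(f_0,\dots,f_{l-1})$ compatible with $E$ give distinct partial sums.

Proposition~\ref{prop:array} and bounded convergence now give $H(f_0,\dots,f_{l-1}\mid[y]_{kql},E)=o(l)$. As $x$ is a function of $E$,
\[
H([x]_{kql},[y]_{kql})\ge H([x]_{kql})+l\big(kh-H(E_0)\big)-o(l).
\]
Thus $\dim\mu_W\ge\alpha+(h-H(E_0)/k)/q$. By Theorem~\ref{thm:rate}, $H(E_0)/k\to\alpha p$ as $k\to\infty$, and \eqref{eq:goal} follows.
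\end{proof}

We now prove that $\dD\G=\dH\Lambda$ for triangular $\G$. If $\pi_1\Lambda$ is a point, then $\Lambda$ is a self-similar subset of a line, and Section~\ref{sec:sep} applies. Otherwise $\pi_1\Lambda$ is infinite. If, in addition, $\Lambda$ lies on a conic, then some small cylinder lies on a smooth graph over the $x$-axis. In that case $\dH\Lambda\le\dH\pi_1\Lambda\le\dD\G$, again by Section~\ref{sec:sep}.

So we may choose six points of $\Lambda$ that have distinct first coordinates and lie on no conic. Both properties are open. Take maps $v_1,\dots,v_6\in\G^*$ with small images $v_i(B)$ containing these points, and put $e_i=v_i\prod_{j\ne i}v_j$. The $e_i$ have common diagonal entries, the intervals $\pi_1e_i(B)$ are disjoint, and no conic meets all the sets $e_i(B)$.

Return to the random word of Section~\ref{sec:scale}, and put $w(k)=p(g_k)-q(g_k)$. Multiplying out the matrices gives
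\begin{equation}\label{eq:shear}
|b(g_k)|\le O(k)\,|a(g_k)|\,2^{\max_{0\le i\le k}w(i)} .
\end{equation}
Let $k_*$ be the first maximiser of $w$ on $[0,j_1n]$. Condition on $k_*$, and on the diagonal entries of $g_{k_*}$ and of all $g_{jn}$, $j\le j_1$.

\emph{Case 1: $w(k_*)>n$.} Let $p>q$ be the exponents of $g_{k_*}$. Both are at least a constant multiple of $n$. By \eqref{eq:shear}, $g_{k_*}(B)$ lies in a rectangle of width $O(2^{-p})$ and height $O(k_*2^{-q})$. Take a maximal family $W$ of values of $g_{k_*}$ with disjoint images of $B$. By maximality and \eqref{eq:frost},
\[
\log\#W\ge H([z]_{p,q})-O(\log n)\ge\max\{sq,\ sp-(p-q)\}-O(\log n).
\]
Some generator has $|a|\ne|c|$, and the linear parts are not simultaneously diagonalisable. So there are $f,f'\in\G$ whose linear parts do not commute. Put $\phi_1=e_1ff'$, and choose $\phi_2\in\{e_2ff',e_2f'f\}$ with a linear part different from that of $\phi_1$. For large $n$, Theorem~\ref{thm:HR}(ii) applies to $\{g\phi_i:g\in W,\ i=1,2\}$. It gives a measure of dimension at least $s-o(1)$.

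In the other two cases $w(k_*)\le n$. By \eqref{eq:shear}, every $g_{jn}$ then satisfies $|b|\le2^{2n}|a|$ for large $n$.

\emph{Case 2: $|w(jn)|\le n$ for some $j\in[j_0,j_1]$.} With $p=p(g_{jn})$, both singular values of $g_{jn}$ are $2^{-p+O(n)}$. By \eqref{eq:frost}, a maximal family $W$ of values of $g_{jn}$ with disjoint images of $B$ has $\log\#W\ge sp-O(n)$. Hence \eqref{eq:triv} gives $\dim\mu_W\ge s-O(1/j_0)$.

\emph{Case 3: $w(jn)<-n$ for all $j\in[j_0,j_1]$.} Put $\Theta=2^{3n}$. Every value of $g_{jn}$ maps $\F_\Theta$ into $\F_{2^{2n+1}}$. For each $j\in[j_0,j_1]$, take a maximal family $W_j$ of these values with disjoint images of $\F_\Theta$. Assign to each value $g$ some $\hat g\in W_j$ with $g\F_\Theta\cap\hat g\F_\Theta\ne\emptyset$. Divide $W_j$ into columns according to $[\pi_1\hat g(0)]_{p(\hat g)}$.

Condition further, for all these $j$, on the integer part of the logarithm of the size of the column containing $\hat g_{jn}$. Apply Lemma~\ref{lem:scale} to the resulting law. It gives $g=g_{jn}$ with exponents $p<q$ and $\psi_1(q)\le\psi_1(p)+\eps$. The map $\hat g$ lies in a column whose size is in a fixed interval $[M_0,2M_0)$. Let $N_0$ be the number of such columns in $W_j$.

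Since the two flag images meet, $|b(g)-b(\hat g)|\le2\Theta|c|$, and $\hat g^{-1}g$ sends some point of $B$ into $B$. So $\hat g^{-1}(z)$ has first coordinate $O(1)$ and second coordinate $O(\Theta)$. It follows that each of $[x]_p$ and the column of $\hat g$ determines the other up to $O(1)$ choices. Also, $\hat g$ and $[x]_q$ determine $[y]_q$ up to $O(\Theta)$ choices. Thus
\[
H([x]_p)\le\log N_0+O(1),\qquad H([y]_q\mid[x]_q)\le\min\{\log M_0,q\}+O(n).
\]
Together with \eqref{eq:frost} at $t=q$, this gives, for large $n$,
\[
s\le\frac{\log N_0}p+\min\Big\{\frac{\log M_0}q,1\Big\}+\eps+O(1/j_0).
\]

Keep a fixed positive proportion of these columns, so that maps in different columns have disjoint intervals $\pi_1g(B)$. Keep $\min\{M_0,\lfloor2^{q-1}\rfloor\}$ maps in each. Compose all retained maps on the left with each of $e_1,\dots,e_6$. For large $n$, the resulting maps send $\F_\Theta$ into itself with disjoint images, and they satisfy the hypotheses of Lemma~\ref{lem:columns}. We obtain a measure of dimension at least $s-\eps-O(1/j_0)$.

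Since $s$, $\eps$ and $j_0$ were arbitrary, $\dD\G=\dH\Lambda$.

\subsection{Strongly irreducible systems}

The next proposition completes the proof of Theorem~\ref{th}. It is a reduction to \cite{HR}, using cone-preserving subsystems as in Morris and Shmerkin \cite{MS}.

\begin{proposition}\label{prop:irr}
If $\G$ is strongly irreducible and not conformal, then $\dUB\Lambda=\dD\G$.
\end{proposition}

\begin{proof}
We may assume that $\Lambda$ is not a point. The linear parts in $\G^*$, scaled to have norm one, accumulate at a matrix of rank one. By irreducibility, its product with some linear part has non-zero trace. So some $f_0\in\G^*$ has eigenvalues of distinct moduli. Choose coordinates in which its linear part is diagonal, with the larger modulus first.

Call a map with linear part $M$ \emph{horizontal} if all entries other than $M_{11}$ have modulus at most $|M_{11}|/10$. Then $M$ and $M^T$ map the slope interval $[-1,1]$ into its interior, and $|(Mv)_1|\ge0.9|M_{11}v_1|$ for vectors $v$ with such slopes. By irreducibility and compactness, any $g\in\G^*$ can be composed on both sides with maps from a fixed finite set so that $|M_{11}|$ becomes comparable to $\|M\|$. Composing further on both sides with a fixed power of $f_0$ makes it horizontal. Denote the result by $g^\circ$.

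Choose $f\in\G^*$ such that $f(B)$ misses the fixed point of $f_0$. By strong irreducibility, after composing on the right we may assume that its linear part has no zero entry. For large $k$, the map $f_1=f_0^kff_0^k$ is horizontal. Its fixed point differs from that of $f_0$, and neither its linear part nor the transpose fixes the slope $0$. Let $\phi_0,\phi_1$ be high powers of $f_0,f_1$. They have disjoint images of $B$ and of $[-1,1]$, and their transposed linear parts have disjoint images of $[-1,1]$.

Let $0<s<s'<\dUB\Lambda$, and write $\alpha_1\ge\alpha_2$ for singular values. If $s\le1$, put $\varphi=\alpha_1^s$ and stop each word when first $\alpha_1\le\delta$. If $s>1$, put $\varphi=\alpha_1\alpha_2^{s-1}$ and stop when first $\alpha_2\le\delta$. Each stopped ellipse is covered by $O(\varphi\delta^{-s})$ balls of radius $\delta$. Sort the stopped maps by the dyadic sizes of their singular values, and by the factors used to form $g^\circ$. For arbitrarily small $\delta$, one class $W_0$ satisfies $N_\delta(\bigcup_{g\in W_0}g(B))\ge\delta^{-s'}$. Take a maximal $W\subset\{g^\circ:g\in W_0\}$ with disjoint images of $\F_1$.

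Suppose that two maps $h,h'$ of the form $g^\circ$, $g\in W_0$, have intersecting images of $\F_1$. Let $M,M'$ be their linear parts. Then $M'v'$ is parallel to $Mv$ for some $v,v'\in\{1\}\times[-1,1]$. These two vectors have comparable lengths, so $M^{-1}M'v'$ is bounded. For $v''=(-M'_{12}/M'_{11},1)$ we have $|M'v''|=O(\alpha_2)$, so $M^{-1}M'v''$ is bounded too. Since $\det(v',v'')\ge0.9$, the matrix $M^{-1}M'$ is bounded. As $h(B)$ meets $h'(B)$, so is the affine map $h^{-1}h'$. Maximality of $W$ therefore gives
\[
\delta^{-s'}=O(\#W\,\varphi\,\delta^{-s}),
\]
where $\varphi$ is evaluated at any member of $W_0$.

The system $W'=\{\phi_ih\phi_j:h\in W,\ i,j\in\{0,1\}\}$ is flag separated and has no common fixed point. Each of its maps has an attracting eigenline with slope in $(-1,1)$ and a repelling one outside this interval. The attracting line changes with $i$. The repelling line changes with $j$, as one sees from the transposes. Hence $W'$ is strongly irreducible and not conformal. By the cone estimate, its Lyapunov exponents are $-\log\alpha_1+O(1)$ and $-\log\alpha_2+O(1)$. So $\dL\mu_{W'}\ge s$ for small $\delta$, and Theorem~\ref{thm:HR}(i) finishes the proof.
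\end{proof}

\section{Box-counting dimension}

By Section~\ref{sec:sep} and Proposition~\ref{prop:irr}, it remains to treat box-like systems. A \textbf{class} of level $n$ is the set $W$ of all maps in $\D_n$ with a given linear part. If $p,q$ are its exponents, put
\[
\beta(W)=s_1+s_2+\frac{\log\#\widetilde W-s_1p-s_2q}{\max\{p,q\}} .
\]
When $\D_n\ne\emptyset$, let $\beta_n$ be the maximum of $\beta(W)$ over the classes of level $n$.

\begin{theorem}\label{thm:boxlike}
For every box-like system, $\dB\Lambda$ exists and equals $\limsup_n\beta_n$. For a carpet, the sequence $\beta_n$ converges.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:boxlike}}

For the upper bound, stop each word when first $\max\{p,q\}\ge t$. The stopped words have lengths comparable to $t$, and there are $t^{O(1)}$ possibilities for the length and the linear part. Consider the stopped words in a class $W$, say with $p\le q$.

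The sets $g(\Lambda)$ with a given $\widetilde g$ lie in a horizontal strip of height $O(2^{-q})$. If the first coordinate is not exceptional, they all project to the same copy of $\pi_1\Lambda$, scaled by $2^{-p}$. If it is exceptional, they project into an interval of length $O(2^{-p})$, and $s_1=1$. In both cases their union is covered by $2^{s_1(q-p)+o(t)}$ balls of radius $2^{-t}$. So the class contributes at most $2^{t\beta(W)+o(t)}$ balls.

For antidiagonal $g$, write $g(\Lambda)=g\sigma(\sigma^{-1}\Lambda)$. Both projections of $\sigma^{-1}\Lambda$ have box-counting dimension $s_1=s_2$, so the same bound holds with the class of $g\sigma$. Hence $\dUB\Lambda\le\limsup_n\beta_n$.

For the lower bound, take a class $W$ of level $n$, again with $p\le q$, and put $L=\log\#\widetilde W$. Choose a random $S\in W$ such that $\widetilde S$ is uniform. By Lemmas~\ref{lem:visible} and~\ref{lem:rates},
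\[
H([z_S]_{kp,kq})\ge k(L-o(n))\qquad\text{for all large }k.
\]
Since $z_S\in\pi_1\Lambda\times\pi_2\Lambda$, this implies
\begin{equation}\label{eq:product}
L\le s_1p+s_2q+o(n).
\end{equation}

It also gives, for any fixed $C$ and large $k$, at least $2^{k(L-o(n))}$ compositions of $k$ maps of $W$ with the following property. The images of $0$ under any two of them differ by at least $C2^{-kp}$ in the first coordinate, or by at least $C2^{-kq}$ in the second. If $C$ is large, a ball of radius $2^{-kq}$ meets at most one of the corresponding copies of $\Lambda$. By projecting, each copy needs at least $2^{s_1k(q-p)-o(k)}$ such balls. Therefore $\dLB\Lambda\ge\beta(W)-o(1)$, which proves the first assertion.

For a carpet, append a fixed word of length $r<n$ to these compositions. They remain distinct after rounding, and they lie in one class of level $kn+r$. Hence $\liminf_{n'}\beta_{n'}\ge\beta_n-o(1)$, and the sequence converges.\qed

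\subsection{Proof of the formula in Theorem \ref{tb}}

There are $n^{O(1)}$ classes of level $n$, and their exponents are comparable to $n$. So the equation for $d_n^1$ gives
\[
d_n^1=s_1+s_2+\max_W\frac{\log\#\widetilde W-s_1p-s_2q}{q}+o(1).
\]
The same holds for $d_n^2$, with denominator $p$. By \eqref{eq:product}, the numerator is at most $o(n)$. Up to $o(1)$, the larger of the two quotients is therefore the one with the larger denominator. Thus $\max\{d_n^1,d_n^2\}=\beta_n+o(1)$, and Theorem~\ref{tb} follows.\qed

\section{On the example}

We prove Theorem~\ref{tex}. In the notation for triangular maps, $(a,b,c)=(\frac14,0,\frac12)$ for $F_u$, and $(a,b,c)=(\frac12,\frac12-\eta,\eta)$ for $G_i$. All six maps are invertible Euclidean contractions.

\subsection{Quadratic irrational parameters}

The attractor of $\{G_0,G_1\}$ is the segment from $(0,0)$ to $(1,1)$. Applying $n$ maps of type $F$, we see that $\Lambda_\tau$ contains the segments
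\[
\big\{\big(4^{-n}x,\ 2^{-n}x+2^{1-n}(k+l\tau)\big):0\le x\le1\big\},\qquad k,l\in\{0,\dots,2^n-1\}.
\]
If $\tau$ is a quadratic irrational, the numbers $k+l\tau$ are $c_\tau2^{-n}$-separated for some $c_\tau>0$. The $4^n$ segments have slope $2^n$, so their mutual distances are at least $c_\tau8^{-n}$. Each has length at least $2^{-n}$. Hence $N_{8^{-n}}(\Lambda_\tau)\ge c'_\tau16^n$, and
\begin{equation}\label{eq:irr}
\dLB\Lambda_\tau\ge4/3 .
\end{equation}

\subsection{Rational parameters}

Let $\tau$ be rational with denominator $Q$. We claim that
\begin{equation}\label{eq:rat}
\dUB\Lambda_\tau\le1+\theta .
\end{equation}
An ellipse $g(B)$ with $\alpha_2(g)$ comparable to $\delta$ is covered by $O(\delta^{-1-\theta}\alpha_1(g)\alpha_2(g)^\theta)$ balls of radius $\delta$. So it suffices to show that $\sum_g\alpha_1(g)\alpha_2(g)^\theta<\infty$. Here and below, sums over $g$ run over the \emph{distinct} maps in $\G^*\cup\{\mathrm{id}\}$.

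Choose one word for each $g$. Every generator satisfies $0\le b\le a$, so
\[
\alpha_1(g)\le a(g)+b(g)+c(g)\le2\sum_{g=g'g''}c(g')a(g''),
\]
where the sum is over the splittings of the chosen word. Different maps $g$, or different splittings, give different pairs of maps $(g',g'')$. Using $\alpha_1\alpha_2^\theta=\alpha_1^{1-\theta}(ac)^\theta$ and the subadditivity of $t\mapsto t^{1-\theta}$, we get
\begin{equation}\label{eq:two}
\sum_g\alpha_1(g)\alpha_2(g)^\theta\le2\Big(\sum_gc(g)a(g)^\theta\Big)\Big(\sum_ga(g)c(g)^\theta\Big).
\end{equation}
The second factor is finite, because the sum of $ac^\theta$ over the six generators is $2^{-\theta}+\eta^\theta<1$.

For the first factor, fix a pattern in the three symbols $F,G_0,G_1$, with $v$ occurrences of $F$. The maps with this pattern share their values of $a$ and $c$, and they differ only by vertical translations. A letter $F_u$ following a prefix $g'$ contributes $c(g')u$ to the translation. Since $1/\eta$ is an integer, this lies in $(c/Q)\mathbb Z$. The total contribution lies in $[0,4]$. So the number of distinct maps with this pattern is at most
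\[
\min\{4^v,\ 5Q/c\}\le4^{\theta v}(5Q/c)^{1-\theta}.
\]
The first factor in \eqref{eq:two} is therefore at most
\[
(5Q)^{1-\theta}\sum_{\text{patterns}}(4^vac)^\theta=(5Q)^{1-\theta}\sum_{n\ge0}\big(2^{-\theta}+2(\eta/2)^\theta\big)^n<\infty .
\]
This proves \eqref{eq:rat}.

\subsection{Proof of Theorem \ref{tex}}

The Hausdorff distance between $\Lambda_\tau$ and $\Lambda_{\tau'}$ is at most $2|\tau-\tau'|$. So their covering numbers at scale $\delta$ are comparable when $|\tau-\tau'|\le\delta$. For $k\ge2$, let
\begin{align*}
U_k&=\{\tau:N_\delta(\Lambda_\tau)<\delta^{-1-\theta-1/k}\text{ for some }\delta<1/k\},\\
V_k&=\{\tau:N_\delta(\Lambda_\tau)>\delta^{-4/3+1/k}\text{ for some }\delta<1/k\}.
\end{align*}
By \eqref{eq:rat}, $U_k$ contains a neighbourhood of every rational in $(0,1)$. By \eqref{eq:irr}, $V_k$ contains a neighbourhood of every quadratic irrational in $(0,1)$. Thus $\bigcap_k(U_k\cap V_k)$ is residual, and each of its elements satisfies the conclusion.\qed

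\end{document}
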